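\documentclass[10pt,conference,onecolumn]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}

\begin{document}

\title{The Limits of Single-Letter Bounds for\\ Cascade Multiterminal Source Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An encoder that observes $X$ sends a message at rate $R_1$ to an encoder that observes $Y$, which then sends a message at rate $R_2$ to a decoder. Cuff, Su, and El Gamal gave inner and outer bounds on the rate-distortion region of this network. We show that neither is tight, and we find how loose each can be. For all finite sources, the two bounds on $R_2$ agree within a factor $1/\lambda$ plus $H(Y)$ bits, where $\lambda$ is the smallest nonzero value of $p(y|x)$. When $Y$ is uniform on $m$ letters and independent of $X$, this factor is $m$, and each bound can miss the true rate by the entire factor. The scheme that beats the inner bound uses a linear code and lets the second encoder look ahead in its source.

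We then show that no computable bound closes the gap. Even for independent sources, no algorithm approximates the minimum sum-rate within any constant number of bits. The same holds for every weighted sum-rate with positive rational weights.
\end{abstract}

\section{Introduction}

A node that relays data in a network often has data of its own, and it must merge the two into one message. The simplest model of this task is the cascade multiterminal network of Cuff, Su, and El Gamal \cite{CSE}. Encoder 1 describes $X^n$ to Encoder 2. Encoder 2 also observes $Y^n$ and sends a single message to the decoder. The decoder has no side information, and its output $Z^n$ is judged by a distortion function $d(x,y,z)$.

For example, suppose that $Z$ must equal a function of $X$ and $Y$. Then the first link needs the conditional graph entropy of Orlitsky and Roche \cite{OR}, and the second needs the entropy of the function \cite{CSE}. For general distortion functions, \cite{CSE} gives an inner bound and an outer bound. In the inner bound, Encoder 2 forwards one part of its incoming message and recompresses the other part together with $Y^n$.

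These bounds reappear in the study of coordination \cite{CPC}. Permuter and Weissman \cite{PW} solved a cascade problem in which both encoders know $Y$. Sefidgaran and Tchamkerten \cite{ST} studied the network with an added direct link to the decoder. For sums of independent Gaussian sources, Yang, Grover, and Kar \cite{YGK} gave a sum-rate converse that becomes tight as the distortion vanishes. To our knowledge, it has remained open whether the inner bound of \cite{CSE} is the rate-distortion region.

Some other communication problems are known to have no algorithmic solution. Li \cite{Li} proved that solvability of network coding is undecidable, and Wydaeghe \cite{Wy} constructed a Gaussian relay network with an uncomputable capacity. Those constructions are free to design the network, whereas here it is a line of three nodes. Our starting point is the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky, and Vidick \cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. The same starting point is used in \cite{QC} for quantum capacity.

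In this paper we first show that the two bounds of \cite{CSE} are always within an explicit factor of each other. We then give a scheme that beats the inner bound by that factor (Section \ref{sec:inner}), and a converse that beats the outer bound by that factor (Section \ref{sec:outer}). These arguments are elementary. In Section \ref{sec:sum} we show that the minimum sum-rate cannot be computed, even approximately. All of our examples have independent sources and zero distortion. They differ from function computation only in that several outputs may be acceptable for one pair $(x,y)$.

\section{Problem Specifics}

\subsection{Objective}

The pairs $(X_i,Y_i)$ are i.i.d.\ according to $p_0(x,y)$. All alphabets are finite, and logarithms are to base two. Encoder 1 maps $X^n$ to a message $M$ of $nR_1$ bits. Encoder 2 maps $(M,Y^n)$ to a message of $nR_2$ bits, from which the decoder forms $Z^n$. A triple $(R_1,R_2,D)$ is achievable if the probability that $\frac1n\sum_i d(X_i,Y_i,Z_i)>D$ can be made arbitrarily small.

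\subsection{Rate-Distortion Region}

The region $\mathcal R$ is the closure of the set of achievable triples. Since $d$ is bounded, a constraint on expected distortion gives the same region.

Let $\mathcal R_{in}$ be the closure of the set of triples satisfying
\begin{equation}\label{eq:in}
R_1\ge I(X;U,V|Y),\qquad R_2\ge I(X;U)+I(Y,V;Z|U),\qquad D\ge \E d(X,Y,Z)
\end{equation}
for some $p_0(x,y)p(u,v|x)p(z|y,u,v)$. Let $\mathcal R_{out}$ be the closure of the set of triples satisfying
\begin{equation}\label{eq:out}
R_1\ge I(X;U|Y),\qquad R_2\ge I(X,Y;Z),\qquad D\ge \E d(X,Y,Z)
\end{equation}
for some $p_0(x,y)p(u|x)p(z|y,u)$. The main result of \cite{CSE} is that $\mathcal R_{in}\subset\mathcal R\subset\mathcal R_{out}$.

For given $(R_1,D)$, we write $R_2^{in}\ge R_2^*\ge R_2^{out}$ for the smallest $R_2$ in these three regions. For $\mu>0$, the weighted sum-rate at zero distortion is
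\[
\Sigma_\mu=\min\{\mu R_1+R_2:(R_1,R_2,0)\in\mathcal R\}.
\]

\section{General Inner Bound}\label{sec:inner}

Encoder 1 does not know $Y$, but it can prepare an answer for every value of $Y$. The cost of forwarding all of these answers is controlled by the outer bound.

\begin{theorem}[Approximation]\label{thm:approx}
Let $\lambda$ be the smallest nonzero value of $p_0(y|x)$. For every distortion function and every $(R_1,D)$,
\[
R_2^{out}\le R_2^*\le R_2^{in}\le \frac1\lambda R_2^{out}+H(Y).
\]
\end{theorem}

\begin{IEEEproof}
Take $(U,Z)$ satisfying (\ref{eq:out}). Given $X=x$, draw variables $Z_y$, $y\in\mathcal Y$, independently of each other and of $Y$. Draw $Z_y$ from $p(z|x,y)$ if $p_0(y|x)>0$, and from $p(z|y)$ otherwise. Put $U'=(Z_y)_y$. The output $Z_Y$ has the same expected distortion as $Z$, and
\[
I(X;U'|Y)\le I(X;U')\le\sum_{x,y:\,p_0(x,y)>0}p_0(x)\,D_{KL}\big(p(z|x,y)\,\|\,p(z|y)\big)\le\frac{I(X;Z|Y)}{\lambda}\le\frac{R_2}\lambda .
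\]
Let $U^*$ be whichever of $U$ and $U'$ has the smaller value of $I(X;\cdot\,|Y)$, so that $I(X;U^*|Y)\le\min\{R_1,R_2/\lambda\}$. Use $U^*$ and its output in (\ref{eq:in}), with $V$ constant. The second rate is at most $I(X;U^*)+H(Y|U^*)=I(X;U^*|Y)+H(Y)$.
\end{IEEEproof}

If $Y$ is uniform on $m$ letters and independent of $X$, the factor is $m$. We now show that the inner bound can lose all of it.

\begin{theorem}[Loss of the inner bound]\label{thm:inner}
Let $m\ge2$, $0<c<m$, and $c'>0$. There are independent sources with $Y$ uniform on $m$ letters, a $\{0,1\}$-valued distortion function, and a rate $R_1$ such that $R_2^{in}>cR_2^*+c'$ at $D=0$.
\end{theorem}

We use the following family of examples. Let $\F$ be a finite field and $b=\log|\F|$. Let $\mathcal T\subset\F$ be a set of labels, with a surjective coloring $\chi:\mathcal T\to\mathcal Y$. With probability $1/m$, the source $X$ is a uniformly random polynomial over $\F$ of degree less than $m$. Otherwise it is an erasure. Let $E$ be the indicator that $X$ is not erased.

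An output is a pair $(t,a)\in\mathcal T\times\F$. Its distortion is zero if $\chi(t)=Y$ and either $X$ is erased or $a=X(t)$. Otherwise its distortion is one. We take $R_1=b$.

\begin{lemma}\label{lem:poly}
Suppose that $(X,M)$ is independent of $Y$, that $X-(M,Y)-Z$ is a Markov chain, that $I(X;M)\le b+\gamma$, and that $\E d\le\gamma$. Then there is a polynomial $\hat P$ of degree less than $m$, determined by $M$, such that with probability $1-o(1)$,
\begin{equation}\label{eq:graph}
Z=(t,\hat P(t))\quad\text{for some $t$ with }\chi(t)=Y.
\end{equation}
Here $o(1)$ vanishes as $\gamma\to0$, uniformly in $M$. Furthermore, $R_2^{in}\ge b-\log|\mathcal T|$ at $(R_1,D)=(b,0)$.
\end{lemma}

\begin{IEEEproof}
For each value of $M$ and each $y$, choose an output of color $y$ that minimizes the conditional expected distortion. These $m$ outputs have distinct labels. Let $\hat P$ interpolate them. Then $\Pr(E=1,\hat P\ne X)\le m\gamma$. By Fano's inequality,
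\[
b+\gamma\ge I(E;M)+\tfrac1m I(X;M|E=1)\ge I(E;M)+b-o(1).
\]
Hence $I(E;M,Y,Z)=I(E;M)=o(1)$. Given $E=1$, statement (\ref{eq:graph}) holds with probability $1-o(1)$. By Pinsker's inequality, it also does so unconditionally.

Now take a distribution in (\ref{eq:in}) with first rate at most $b+\gamma$ and distortion at most $\gamma$, and put $M=(U,V)$. The law of $(U,X)$ given $E=1$ is within $o(1)$ of the law of $(U,\hat P)$ in total variation. The conditional entropy of a variable on a fixed finite alphabet is uniformly continuous in the joint law, so
\[
I(X;U)\ge\tfrac1m I(X;U|E=1)\ge b-\tfrac1m H(\hat P|U)-o(1).
\]
For each $y$, draw $Z_y$ from $p(z|M,y)$. By (\ref{eq:graph}), these $m$ variables determine $\hat P$ with probability $1-o(1)$, and $H(Z|M,Y)\le\log|\mathcal T|+o(1)$. Therefore
\[
I(Y,V;Z|U)\ge \tfrac1m\sum_yH(Z_y|U)-H(Z|M,Y)\ge\tfrac1mH(\hat P|U)-\log|\mathcal T|-o(1).
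\]
Add the last two displays and let $\gamma\to0$.
\end{IEEEproof}

To do better, Encoder 1 uses the same linear code for every coefficient, in the spirit of K\"orner and Marton \cite{KM}. Encoder 2 reads a block of its source and then picks one evaluation point that serves the whole block.

\begin{IEEEproof}[Proof of Theorem \ref{thm:inner}]
Let $k$ be a multiple of $m$, and let $q\ge km^k$ be prime. Let $\F$ have characteristic $q$, and let $\mathcal T=\F_q$. Choose $\chi$ so that every word in $\mathcal Y^k$ equals $(\chi(\tau+1),\dots,\chi(\tau+k))$ for some $\tau$. This can be done by writing all the words one after another.

We apply the inner bound of \cite{CSE} to blocks of $k$ letters. Regard $X^k$ as an erased version of independent uniform polynomials $V=(P_1,\dots,P_k)$. Write
\[
\big(P_1(t+1),\dots,P_k(t+k)\big)=\sum_{r=0}^{m-1}v_rt^r,\qquad v_r\in\F^k .
\]
Let $\mathcal C\subset\F^k$ be a Reed--Solomon code of dimension $k/m$, and let $U$ list the cosets $v_r+\mathcal C$. Given $Y^k$, choose $\tau$ with $\chi(\tau+i)=Y_i$ for all $i$, and put $Z_i=(\tau+i,P_i(\tau+i))$.

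The distortion is zero, and $I(X^k;U,V|Y^k)=kb$. Let $K$ be the number of unerased letters. Given $U$, any $k/m$ of the polynomials are independent and uniform, and they determine the rest. Thus
\[
I(X^k;U)=mb\,\E(K-k/m)^+\le mb\sqrt k .
\]
The vector of output values is $\sum_rv_r\tau^r$, which lies in a coset of $\mathcal C$ determined by $(U,\tau)$. So $H(Z^k|U)\le\log q+kb/m$. Together with Lemma \ref{lem:poly}, this gives
\[
R_2^*\le\Big(\frac1m+\frac m{\sqrt k}\Big)b+\log q,\qquad R_2^{in}\ge b-\log q .
\]
Choose $k$ large, and then let $b\to\infty$ with $q$ fixed.
\end{IEEEproof}

\section{General Outer Bound}\label{sec:outer}

The scheme above makes $Z_i$ depend on future values of $Y$. This is necessary for any gain over the inner bound, whatever the sources.

\begin{lemma}\label{lem:causal}
Let $M$ be a function of $X^n$, and let each $Z_i$ be a function of $(M,Y^i)$. Then
\[
\tfrac1n\Big(H(M),\,H(Z^n),\,\sum_i\E d(X_i,Y_i,Z_i)\Big)\in\mathcal R_{in}.
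\]
\end{lemma}

\begin{IEEEproof}
Put $V_i=(M,X_{i+1}^n,Y^{i-1})$ and $U_i=(Z^{i-1},X_{i+1}^n)$. Then $U_i$ is a function of $V_i$, the output $Z_i$ is a function of $(V_i,Y_i)$, and $V_i-X_i-Y_i$ is a Markov chain. We have $H(M)\ge I(X^n;M|Y^n)\ge\sum_iI(X_i;V_i|Y_i)$. By the Csisz\'ar sum identity \cite{EK},
\[
\sum_iI(X_i;U_i)=\sum_iI(X_i;Z^{i-1}|X_{i+1}^n)=\sum_iI(Z_i;X_{i+1}^n|Z^{i-1})=H(Z^n)-\sum_iH(Z_i|U_i).
\]
Finally, $H(Z_i|U_i)=I(Y_i,V_i;Z_i|U_i)$. Choose $i$ uniformly at random and include it in $U$.
\end{IEEEproof}

\begin{theorem}[Loss of the outer bound]\label{thm:outer}
Let $m\ge2$, $0<c<m$, and $c'>0$. There are independent sources with $Y$ uniform on $m$ letters, a $\{0,1\}$-valued distortion function, and a rate $R_1$ such that $R_2^*>cR_2^{out}+c'$ at $D=0$.
\end{theorem}

\begin{IEEEproof}
Use the example of Section \ref{sec:inner} with a single label $t_y$ of each color $y$, and with $R_1=b$. In (\ref{eq:out}), let $U$ be a uniform polynomial of which $X$ is an erased version, and let $Z=(t_Y,U(t_Y))$. This gives $R_2^{out}\le b/m+\log m$.

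Now take a code with rates at most $b+\gamma$ and $R_2^*+\gamma$, and with expected distortion at most $\gamma$. Lemma \ref{lem:poly} applies at a uniformly random time $i$, with $(M,i)$ in the role of $M$. It gives polynomials $\hat P_i$, determined by $M$, such that $Z'_i=(t_{Y_i},\hat P_i(t_{Y_i}))$ differs from $Z_i$ at an expected fraction $o(1)$ of the times. By Fano's inequality, $H(Z'^n)\le n(R_2^*+o(1))$.

Apply Lemma \ref{lem:causal} to $Z'^n$ and let $\gamma\to0$. We get $R_2^*\ge R_2^{in}\ge b-\log m$. Now let $b\to\infty$.
\end{IEEEproof}

\section{Sum-Rate}\label{sec:sum}

Since both bounds can be far from the truth, it is natural to look for a better pair that meet. No computable pair does.

\begin{theorem}[Uncomputability]\label{thm:main}
Consider independent sources with rational probabilities, and $\{0,1\}$-valued distortion functions for which zero distortion is achievable. For every rational $\mu>0$ and every constant $c$, no algorithm computes $\Sigma_\mu$ within $c$ bits from $(p_0,d)$. Furthermore, no algorithm, given $(p_0,d)$ and a rational triple, halts exactly when the triple lies outside $\mathcal R$.
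\end{theorem}

The second statement excludes single-letter characterizations of the usual kind. Suppose that a region is described by finitely many non-strict linear inequalities, with rational coefficients, in the rates, the distortion, entropies, and expectations. Suppose also that its auxiliary alphabets have computable sizes. The largest violation of these inequalities is a computable continuous function on a simplex, so its minimum is computable. Non-membership can then be confirmed in finite time. The same applies to expressions on any computable number of letters.

To prove the theorem, we design sources for which Encoder 2 saves rate by pairing the outputs at different times. We show that any code with the same saving must define such pairings. The distortion function then tests the pairings, viewed as permutations.

\subsection{Testing Permutations}

The only deep result that we use is the following. It is obtained from \cite[Theorems 7.3 and 7.4]{BCLV} and \cite{BCV} by taking the conjunction of the challenges of positive probability in the subgroup test.

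\begin{theorem}[\cite{BCLV,BCV}]\label{thm:BCLV}
From a Turing machine one can compute a finite set $\mathcal K$ of words in a finitely generated free group, and a Boolean combination $\psi$ of the statements $g\omega=\omega$, $g\in\mathcal K$, with the following properties. If the machine halts, some action of the free group on a nonempty finite set satisfies $\psi$ at every point $\omega$. If it does not halt, there is an $\eta>0$ such that every such action violates $\psi$ at a fraction at least $\eta$ of the points.
\end{theorem}

We first remove negations. We may assume that $\mathcal K$ is a nonempty set of nonempty words, and that $\psi$ is built with AND and OR from the statements $g\omega=\omega$ and $g\omega\ne\omega$. Add a generator $J$, and three generators $\kappa_{g,1},\kappa_{g,2},\kappa_{g,3}$ for each $g\in\mathcal K$. Replace each statement $g\omega\ne\omega$ by
\begin{equation}\label{eq:neg}
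\bigvee_{r=1}^3\big(\kappa_{g,r}\,\omega=\omega\ \text{ and }\ \kappa_{g,r}\,g\,\omega=Jg\,\omega\big).
\end{equation}
The result is a monotone formula $\varphi$ in atoms of the form $f\omega=g\omega$.

Let $\mathcal G$ consist of the empty word $e$, all generators and their inverses (the letters), and all suffixes of the words in $\varphi$. The \emph{relations} are the following triples:
\begin{itemize}
\item $(x,g,xg)$, for each letter $x$ and word $g$ with $xg\in\mathcal G$;
\item $(x,x^{-1},e)$, for each generator $x$;
\item $(e,g,g)$, for each $g\in\mathcal G$.
\end{itemize}
Let $\Omega=\{1,\dots,n\}\times\{0,1\}$ and $N=2n$. Write $\bar\omega$ for $\omega$ with its second coordinate flipped. A \emph{model} is a family of permutations $(\sigma_g)_{g\in\mathcal G}$ of $\Omega$ with $\sigma_e\omega=\omega$ and $\sigma_J\omega=\bar\omega$. A point $\omega$ is \emph{good} if $\sigma_f\sigma_g\omega=\sigma_h\omega$ for every relation $(f,g,h)$, and $\varphi$ holds when its atoms are read as $\sigma_f\omega=\sigma_g\omega$.

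\begin{lemma}\label{lem:model}
If the machine halts, some model has only good points. Otherwise, the fraction of points that are not good is bounded away from zero over all models.
\end{lemma}

\begin{IEEEproof}
If the machine halts, let the action of Theorem \ref{thm:BCLV} move the first coordinate of $\Omega$. For each $g\in\mathcal K$, color $\{1,\dots,n\}$ with three colors so that $i$ and $gi$ have different colors whenever $gi\ne i$. Let $\kappa_{g,r}$ fix the points of color $r$ and flip the others. Then (\ref{eq:neg}) holds wherever $g\omega\ne\omega$.

Conversely, suppose that all but a fraction $\epsilon$ of the points of a model are good. The permutations assigned to the generators define an action of the free group. By induction on length, each $g\in\mathcal G$ acts as $\sigma_g$ on all but a fraction $O(\epsilon)$ of the points. Since $J$ has no fixed point, (\ref{eq:neg}) implies $g\omega\ne\omega$. So $\psi$ fails at a fraction $O(\epsilon)$ of the points, and Theorem \ref{thm:BCLV} bounds $\epsilon$ from below.
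\end{IEEEproof}

\subsection{Committing Encoder 1}

We want Encoder 1 to make a choice that Encoder 2 must respect. A \emph{rule} consists of nonempty finite sets $\mathcal S,\mathcal A,\mathcal Y_0,\mathcal T,\mathcal B$, a surjection $\chi:\mathcal T\to\mathcal Y_0$, and a map $\Phi:\mathcal S\times\mathcal A\times\mathcal T\to\mathcal B$.

A \emph{strategy} is a random tuple $(S^n,A^n,Y_0^n,T^n)$ in which $S^n$ and $Y_0^n$ are uniform, $V^n=(S^n,A^n)$ is independent of $Y_0^n$, and $\chi(T_i)=Y_{0,i}$ for all $i$. Its \emph{cost} is $H(W^n)/n$, where $W_i=(T_i,\Phi(V_i,T_i))$.

We turn a rule into a source coding problem by attaching a random tag to each possible output, as in message authentication. Let $X=(S,\theta)$, where $S$ is uniform on $\mathcal S$ and $\theta:\mathcal T\times\mathcal B\to\{0,1\}$ is a uniformly random function. The output alphabet $\mathcal Z$ is the disjoint union of $\mathcal T\times\mathcal B\times\{0,1\}$ and $\mathcal S\times\mathcal A\times\{0,1\}^{\mathcal T}$. Let $Y=(Y_0,C)$, where $Y_0$ is uniform and $C$ is a bit with $\Pr(C=1)=\pi=1/\lceil\log|\mathcal Z|\rceil$. The variables $S,\theta,Y_0,C$ are independent. The distortion is zero in the following two cases, and one otherwise:
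\begin{itemize}
\item $C=0$ and $Z=(t,a,\theta(t,a))$, for some $(t,a)$ with $\chi(t)=Y_0$;
\item $C=1$ and $Z=\big(v,(\theta(t,\Phi(v,t)))_{t\in\mathcal T}\big)$, for some $v\in\{S\}\times\mathcal A$.
\end{itemize}
Put $r_1=\log|\mathcal S|+|\mathcal T|$.

\begin{lemma}\label{lem:commit}
(a) Suppose that a strategy has cost $c$, that $A^n$ is a function of $S^n$, and that $T^n$ is a function of $Y_0^n$. Then $(r_1,c+3,0)\in\mathcal R$.

(b) If $(R_1,R_2,0)\in\mathcal R$, then $R_1\ge r_1$, and some strategy has cost at most
\[
R_2+3+(R_1-r_1)\,\frac{\log|\mathcal T\times\mathcal B|}{|\mathcal Y_0|}.
\]
\end{lemma}

\begin{IEEEproof}
(a) For each $i$, Encoder 1 sends $S_i$ and the $|\mathcal T|$ tags $\theta_i(t,\Phi(V_i,t))$. Encoder 2 sets $Z_i=(W_i,\theta_i(W_i))$ if $C_i=0$. If $C_i=1$, it lets $Z_i$ be $V_i$ together with the tags. The distortion is zero, and $H(Z^n)\le H(W^n)+3n$. Repeat this over many blocks and compress the outputs losslessly.

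(b) Take a code with rates at most $R_1+\gamma$ and $R_2+\gamma$, and with expected distortion at most $\gamma$. All quantities below are averaged over the time $i$, and $o(1)$ refers to $\gamma\to0$.

Given $M$, the pair $(Y^n,Z^n)$ is independent of $X_i$. Hence some function of $M$ is a correct output for $C_i=1$, except with probability at most $\gamma/\pi$. Let $(\hat S_i,A_i)$ be its first part, and put $\Gamma_i=\{(t,\Phi(\hat S_i,A_i,t)):t\in\mathcal T\}$.

Let $K_i$ be the set of pairs $(t,a)$ whose tag $\theta_i(t,a)$ can be guessed, given the value of $M$, with error probability at most $\sqrt\gamma$. An output that states the tag of any other pair is wrong with conditional probability more than $\sqrt\gamma$. So with probability $1-o(1)$ we have $\hat S_i=S_i$ and $\Gamma_i\subset K_i$, and if $C_i=0$ then $Z_i$ begins with a pair $(t,a)\in K_i$ with $\chi(t)=Y_{0,i}$. Since $S_i$ and the tags are mutually independent,
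\[
R_1+\gamma\ge I(X_i;M)\ge\log|\mathcal S|+\E|K_i|-o(1)\ge r_1+\E|K_i\setminus\Gamma_i|-o(1).
\]
In particular, $R_1\ge r_1$.

Each pair in $K_i\setminus\Gamma_i$ serves only one value of $Y_{0,i}$, and $Y_{0,i}$ is independent of $M$. Thus, except with probability at most $\pi+(R_1-r_1)/|\mathcal Y_0|+o(1)$, the output $Z_i$ begins with $(t,\Phi(S_i,A_i,t))$ for some $t$ with $\chi(t)=Y_{0,i}$. In that case put $T_i=t$. Otherwise let $T_i$ be any preimage of $Y_{0,i}$. This defines a strategy. The bound on its cost follows from $H(W^n)\le H(Z^n)+\sum_iH(W_i|Z_i)$ and Fano's inequality, for small $\gamma$.
\end{IEEEproof}

\subsection{The Sources}

Fix a Turing machine and an integer $j\ge2$. We now define a rule. Each time $i$ carries the two points $(i,0)$ and $(i,1)$ of $\Omega$, and we describe the variables attached to one point $\omega$.

The source $Y_0$ contains two $j$-bit \emph{identifiers} $\alpha_\omega$ and $\beta_\omega$. The label $T$ contains a copy of $Y_0$, which defines $\chi$. It also contains $j$-bit strings $\alpha^g_\omega$ and $\beta^g_\omega$ for all $g\in\mathcal G$. These are meant to be the identifiers of $\sigma_g\omega$. The set $\mathcal T$ admits only labels such that, at both points,
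\begin{equation}\label{eq:label}
\alpha^e_\omega=\alpha_\omega,\quad\beta^e_\omega=\beta_\omega,\quad\alpha^J_\omega=\alpha_{\bar\omega},\quad\text{and $\varphi$ holds with its atoms read as }\alpha^f_\omega=\alpha^g_\omega .
\end{equation}
Setting $\alpha_\omega^g=\alpha_\omega$ for all $g\ne J$ makes every atom true, so $\chi$ is surjective.

A \emph{link} is a pair $(u,w)$ of parts of the label. The links are
\[
(\alpha,\alpha^g)\ \text{ and }\ (\beta,\beta^g)\ \text{ for each } g\in\mathcal G,\qquad
\big((\alpha^f,\beta),(\alpha^h,\beta^g)\big)\ \text{ for each relation }(f,g,h).
\]
Number them $\ell=1,\dots,\Lambda$, and put
\[
b_\ell=j^{\ell+3},\qquad k_\ell=j^{(\Lambda+1)\ell}.
\]
Link $\ell$ uses the field with $2^{b_\ell}$ elements. Shorter bit strings are regarded as field elements by padding with zeros.

For each link and each point there are six further variables, written here without the index $\ell$:
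\begin{itemize}
\item polynomials $P_\omega$ and $Q_\omega$, of degrees less than $k_\ell$ and $j$ respectively, which make up $S$;
\item polynomials $P'_\omega$ and $Q'_\omega$, with the same degree bounds, which make up $A$;
\item a $j^2$-bit \emph{seed} $y_\omega$ in $Y_0$, and an unconstrained $j^2$-bit seed $y'_\omega$ in $T$.
\end{itemize}
The value of $\Phi$ lists, for each link and both points, the two field elements
\[
a_\omega=P_\omega(u_\omega)+Q'_\omega(y'_\omega),\qquad c_\omega=P'_\omega(w_\omega)+Q_\omega(y_\omega).
\]
Put $r_2=2\sum_\ell b_\ell+\lceil\log|\mathcal T|\rceil+3$. The sources, the distortion function, and the integers $r_1,r_2$ are computable from the machine and $j$.

\begin{lemma}\label{lem:gap}
If the machine halts, then $(r_1,r_2,0)\in\mathcal R$ for every $j$. If it does not halt, then for each $\mu>0$ we have $\Sigma_\mu>\mu r_1+r_2+j$ for all large $j$.
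\end{lemma}

Theorem \ref{thm:main} follows from this lemma. With either kind of algorithm, a search over $j$ would confirm in finite time that a non-halting machine does not halt. This would decide the halting problem. The rest of the section proves the lemma.

\subsection{Achievability}

Suppose that the machine halts, and take a model with only good points. Put $\alpha^g_\omega=\alpha_{\sigma_g\omega}$ and $\beta^g_\omega=\beta_{\sigma_g\omega}$. Since $\varphi$ is monotone, (\ref{eq:label}) holds.

Every link satisfies $w_\omega=u_{\sigma_g\omega}$, with $g$ as in its definition. For that link choose
\[
P'_\omega=P_{\sigma_g\omega},\qquad Q'_{\sigma_g\omega}=Q_\omega,\qquad y'_{\sigma_g\omega}=y_\omega .
\]
Then $c_\omega=a_{\sigma_g\omega}$, so only half of the field elements need to be described. The cost is at most $r_2-3$, and Lemma \ref{lem:commit}(a) applies.

\subsection{Converse: Entropy Bounds}

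Suppose that $\Sigma_\mu\le\mu r_1+r_2+j$ for infinitely many $j$. We will construct models with an arbitrarily small fraction of points that are not good. By Lemma \ref{lem:model}, the machine then halts. From here on, limits are taken along these values of $j$. All estimates are uniform in $n$, and constants depend only on the machine and $\mu$.

A minimizing pair has $R_1\ge r_1$. Hence $R_2\le r_2+j$ and $R_1-r_1\le(r_2+j)/\mu$. Both $r_2$ and $\log|\mathcal B|$ are polynomially bounded in $j$, while $\log|\mathcal T|=O(j^2)$ and $|\mathcal Y_0|\ge2^j$. So Lemma \ref{lem:commit}(b) gives a strategy with
\begin{equation}\label{eq:budget}
H(W^n)\le N\sum_\ell b_\ell+O(Nj^2).
\end{equation}
Fix this strategy. For $G\subset\Omega$, write $w_G=(w_\omega)_{\omega\in G}$, and likewise for other variables. Let $W_{[\ell]}=(T^n,a_\Omega,c_\Omega)$ consist of all labels and the values of link $\ell$. When one link is under discussion, write $b=b_\ell$ and $k=k_\ell$. Put $\delta=1/(k_\Lambda b_\Lambda)$.

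The first lemma says that $a_\omega$ costs $b$ bits wherever $u_\omega$ is hard to guess. Its proof uses conditionally independent copies, a device familiar from \cite{ZY}.

\begin{lemma}\label{lem:copies}
Let $\Theta$ be a random variable that determines $V^n$, and let $\Theta_0$ be a function of $\Theta$. Define the random set $B=\{\omega:p(u_\omega|\Theta)\ge\delta\}$, where $p(u_\omega|\Theta)$ is the conditional probability of the realized value. Then
\[
H(W_{[\ell]}|\Theta_0)\ge b(N-\E|B|)-H(\Theta_0)/k-2Nj^3 .
\]
\end{lemma}

\begin{IEEEproof}
Draw $k$ copies of $W_{[\ell]}$, conditionally independent given $\Theta$. They all use the same polynomials. Let $e_\omega$ count the copies whose $u_\omega$ repeats that of an earlier copy. Then $\E e_\omega\le k\Pr(\omega\in B)+k^2\delta$.

The copies and $Q'_\omega$ reveal $P_\omega$ at $k-e_\omega$ distinct points, which leaves $2^{be_\omega}$ possibilities for it. Therefore
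\[
Nkb=H(P_\Omega)\le H(\Theta_0)+kH(W_{[\ell]}|\Theta_0)+Njb+b\big(k\,\E|B|+Nk^2\delta\big).
\]
Divide by $k$, and use $jb/k\le j^3$ and $bk\delta\le1$.
\end{IEEEproof}

This lemma lets us treat the links separately. Take $\Theta=V^n$, and let $\Theta_0$ list the polynomials of links $1,\dots,\ell-1$. Then $H(\Theta_0)/k_\ell=O(Nj)$. Each $u_\omega$ contains $\alpha_\omega$ or $\beta_\omega$, so $p(u_\omega|V^n)\le2^{-j}<\delta$ for large $j$, and $B$ is empty. Hence
\[
H(W_{[\ell]}|W_{[1]},\dots,W_{[\ell-1]})\ge H(W_{[\ell]}|\Theta_0)-H(T^n)\ge Nb_\ell-O(Nj^3).
\]
Subtracting these bounds for the links after $\ell$ from (\ref{eq:budget}) gives
\begin{equation}\label{eq:link}
H(W_{[\ell]})\le N\sum_{\ell'\le\ell}b_{\ell'}+O(Nj^3)=Nb_\ell(1+o(1)).
\end{equation}

The second lemma says that the values $c_\omega$ already use up this budget.

\begin{lemma}\label{lem:query}
Let $L_\omega=(y_\omega,w_\omega,c_\omega)$. Then $H(L_\Omega)\ge Nb(1-o(1))$.
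\end{lemma}

\begin{IEEEproof}
We use the list form of Fano's inequality. If $\xi$ is uniform, and a list determined by $\zeta$ contains at most a fraction $2^{-s}$ of its values, then $\xi$ is in the list with probability at most $(I(\xi;\zeta)+1)/s$.

Order the points, and let $U_\omega=(L_{\omega'})_{\omega'<\omega}$. Let $\mathcal L_\omega$ be the set of values of $c_\omega$ whose conditional probability given $U_\omega$ is at least $2^{-b+b/\sqrt j}$. We have
\[
H(L_\Omega)\ge\sum_\omega H(c_\omega|U_\omega)\ge (b-b/\sqrt j)\sum_\omega\Pr(c_\omega\notin\mathcal L_\omega).
\]
It therefore suffices to show that $\sum_\omega\Pr(c_\omega\in\mathcal L_\omega)=o(N)$.

Call a polynomial $Q$ of degree less than $j$ \emph{rich} if, for some field element $z$, at least $j$ seeds $y$ satisfy $z+Q(y)\in\mathcal L_\omega$. A rich polynomial is determined by $z$, by $j$ seeds, and by $j$ elements of $\mathcal L_\omega$. So the number of rich polynomials is at most
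\[
2^b\big(2^{j^2}|\mathcal L_\omega|\big)^j\le2^{jb}\,2^{-(\sqrt j-2)b}.
\]
The $Q_\omega$ are independent, so $\sum_\omega I(Q_\omega;U_\omega)\le H(L_\Omega)\le2Nb$. By Fano's inequality, $\sum_\omega\Pr(Q_\omega\text{ is rich})=o(N)$.

Suppose that $Q_\omega$ is not rich. There are at most $2^{2j}$ possible values $w$, so at most $j2^{2j}$ seeds $y$ satisfy $P'_\omega(w)+Q_\omega(y)\in\mathcal L_\omega$ for some $w$. This list of seeds is determined by $(U_\omega,V^n)$, and it contains $y_\omega$ if $c_\omega\in\mathcal L_\omega$. Now $U_\omega$ is a function of $V^n$, $w_\Omega$, and the earlier seeds. The seeds are independent of each other and of $V^n$. Thus
\[
\sum_\omega I(y_\omega;U_\omega,V^n)\le I(y_\Omega;w_\Omega|V^n)\le2jN .
\]
By Fano's inequality, this case contributes at most $N(2j+1)/(j^2-3j)=o(N)$.
\end{IEEEproof}

Let $\Xi$ consist of $V^n$ and the seeds $y_\Omega$ of all links. The identifiers $\alpha_\Omega,\beta_\Omega$ are independent of $\Xi$. The two lemmas combine to show that revealing $w$ on any set makes $u$ easy to guess on a set of nearly the same size.

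\begin{lemma}\label{lem:star}
Fix a link. For any random set $G\subset\Omega$, the set $B=\{\omega:p(u_\omega|\Xi,G,w_G)\ge\delta\}$ satisfies $\E|B|\ge\E|G|-o(N)$, uniformly in $G$.
\end{lemma}

\begin{IEEEproof}
Put $\Theta=(\Xi,G,w_G)$ and $\Theta_0=(G,L_G)$, which is a function of $\Theta$. Each $L_\omega$ has $b(1+o(1))$ bits. So $H(\Theta_0)=O(Nb)$, and Lemma \ref{lem:query} gives $H(\Theta_0)\ge b\,\E|G|-o(Nb)$. By (\ref{eq:link}),
\[
H(W_{[\ell]}|\Theta_0)\le H(W_{[\ell]})+N-H(\Theta_0)\le b(N-\E|G|)+o(Nb).
\]
Compare this with Lemma \ref{lem:copies}.
\end{IEEEproof}

\subsection{Converse: Recovering the Permutations}

We now pass to a single outcome of the strategy. Regard the strings $\alpha^g_\omega,\beta^g_\omega$ as the entries of an array $\xi$ with $2|\mathcal G|N$ positions. Symbols such as $\alpha^g_G$ and $u_G$ will also denote the sets of positions they occupy. For sets of positions $F$ and $F'$, define the random variables
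\[
\rho(F)=-\tfrac1j\log p(\xi_F|\Xi),\qquad\rho(F|F')=\rho(F\cup F')-\rho(F')\ge0 .
\]
The source identifiers $\alpha=\alpha^e$ and $\beta=\beta^e$ are uniform given $\Xi$. Hence
\begin{equation}\label{eq:free}
\rho(F|F')=|F\setminus F'|\qquad\text{for }F,F'\subset\alpha_\Omega\cup\beta_\Omega .
\end{equation}

\begin{lemma}\label{lem:outcome}
Fix $\epsilon>0$. With probability $1-o(1)$, all of the following hold.
\begin{enumerate}
\item $\rho(F)\le|F|+\epsilon N$ for all $F$.
\item $\rho(F|F'')\le\rho(F|F')+\epsilon N$ for all $F$ and all $F'\subset F''$.
\item $\rho(\alpha^f_G|\alpha^g_G)\le\epsilon N$ whenever $\alpha^f_\omega=\alpha^g_\omega$ for all $\omega\in G$.
\item For every link and every $G\subset\Omega$, some $B\subset\Omega$ has $|B|\ge|G|-\epsilon N$ and $\rho(u_B|w_G)\le\epsilon N$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
There are only $2^{O(N)}$ choices of the sets involved. For each choice we may therefore discard an event of probability $2^{-N\sqrt j}$.

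The ratio $p(\xi_F|\xi_{F'},\Xi)/p(\xi_F|\xi_{F''},\Xi)$ has expectation at most one, so 2) follows from Markov's inequality. Next, consider a list of at most $2^s$ values determined by $(\Xi,\xi_{F'})$. Summing over the list gives
\begin{equation}\label{eq:list}
\Pr\big(\xi_F\text{ is in the list and }\rho(F|F')>s/j+N/\sqrt j\big)\le2^{-N\sqrt j}.
\end{equation}
The list of all values gives 1), and a list with one value gives 3).

For 4), fix a link. Let $G^*$ be the first set, in a fixed order, for which 4) fails, or $\Omega$ if there is none. Let $B^*$ be the corresponding set of Lemma \ref{lem:star}. For fixed $G$ and $B$, on the event $\{G^*=G,B^*=B\}$, the value $u_B$ lies in a list of size at most $\delta^{-N}$ determined by $(\Xi,w_G)$. Since $\log(1/\delta)=O(\log j)$, (\ref{eq:list}) shows that $\rho(u_{B^*}|w_{G^*})\le\epsilon N$ with probability $1-o(1)$.

On this event, $|G^*|-|B^*|>\epsilon N$ if 4) fails, and $|G^*|-|B^*|\ge0$ if it holds. Hence $\epsilon N\Pr(\text{4) fails})\le\E|G^*|-\E|B^*|+o(N)\le o(N)$.
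\end{IEEEproof}

We also need a stability property of Boolean algebras, of the kind studied by Farah \cite{Fa}. Write $G\approx G'$ if $|G\triangle G'|=O(\epsilon N)$.

\begin{lemma}\label{lem:bool}
Let $\phi$ map subsets of $\Omega$ to subsets of $\Omega$. Suppose that $|\phi(G)|=|G|+O(\epsilon N)$ and $\phi(G\cup G')\approx\phi(G)\cup\phi(G')$ for all $G,G'$. Then some permutation $\sigma$ satisfies $\phi(G)\approx\sigma G$ for all $G$.
\end{lemma}

\begin{IEEEproof}
The sets $\phi(G)$ and $\phi(G^c)$ nearly cover $\Omega$, and their sizes add up to $N+O(\epsilon N)$. So $\phi(G^c)\approx\phi(G)^c$, and therefore $\phi(G\triangle G')\approx\phi(G)\triangle\phi(G')$.

We use the linearity test of \cite{BLR}, in the form proved in \cite{BCHKS}: any $f:\F_2^N\to\F_2$ differs from some linear function on a fraction at most $\Pr(f(x)+f(x')\ne f(x+x'))$ of its inputs, where $x,x'$ are independent and uniform. For each $\omega$, apply this to the indicator of $\omega\in\phi(G)$, as a function of $G$. We obtain sets $F_\omega\subset\Omega$ such that
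\[
\phi'(G)=\{\omega:|G\cap F_\omega|\text{ is odd}\}
\]
satisfies $\E|\phi(G')\triangle\phi'(G')|=O(\epsilon N)$ for uniformly random $G'$. Any fixed $G$ is the symmetric difference of the two uniform sets $G'$ and $G\triangle G'$. Hence $\phi(G)\approx\phi'(G)$ for every $G$.

Taking $G=\Omega$ shows that only $O(\epsilon N)$ of the sets $F_\omega$ are empty. Now let $G$ contain each point independently with probability $1/4$. Comparing expected sizes gives
\[
\sum_\omega\tfrac12\big(1-2^{-|F_\omega|}\big)=N/4+O(\epsilon N).
\]
A term equals $1/4$ if $|F_\omega|=1$, and is at least $3/8$ if $|F_\omega|\ge2$. So $F_\omega$ is a single point $s(\omega)$ for all $\omega$ in a set $\Omega_1\approx\Omega$. Since $\phi'(s(\Omega_1))\supset\Omega_1$, the image $s(\Omega_1)$ has size $N-O(\epsilon N)$. Thus $s$ agrees with a permutation at all but $O(\epsilon N)$ points. Let $\sigma$ be the inverse of that permutation.
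\end{IEEEproof}

\begin{IEEEproof}[End of the proof of Lemma \ref{lem:gap}]
Fix $\epsilon>0$, a large $j$, and an outcome satisfying Lemma \ref{lem:outcome}. Write $F\preceq F'$ if $\rho(F|F')=O(\epsilon N)$, and $F\equiv F'$ if this holds in both directions. By the chain rule and 2), the relation $\preceq$ is transitive and is preserved by unions. Each use only enlarges the constant, and we make a bounded number of uses.

\emph{The permutations.} Consider the link $(\alpha,\alpha^g)$. For each $G$, let $\phi(G)$ be a set $B$ given by 4). By 1) and (\ref{eq:free}),
\[
0\le\rho(\alpha^g_G|\alpha_B)=\rho(\alpha^g_G)+\rho(\alpha_B|\alpha^g_G)-|B|\le|G|-|B|+2\epsilon N\le3\epsilon N .
\]
So $|\phi(G)|=|G|+O(\epsilon N)$ and $\alpha^g_G\equiv\alpha_{\phi(G)}$. It follows that $\alpha_{\phi(G\cup G')}\equiv\alpha_{\phi(G)\cup\phi(G')}$. By (\ref{eq:free}), this means that $\phi(G\cup G')\approx\phi(G)\cup\phi(G')$.

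Lemma \ref{lem:bool} now applies, and the links $(\beta,\beta^g)$ are handled in the same way. We obtain permutations $\sigma_g$ and $\tau_g$ such that
\begin{equation}\label{eq:perm}
\alpha^g_G\equiv\alpha_{\sigma_gG},\qquad\beta^g_G\equiv\beta_{\tau_gG}\qquad\text{for all }G\subset\Omega .
\end{equation}
By (\ref{eq:label}), we may take $\sigma_e\omega=\omega$ and $\sigma_J\omega=\bar\omega$. Thus $(\sigma_g)$ is a model.

We will use the following observation twice. If two permutations satisfy $\sigma G\approx\sigma'G$ for all subsets $G$ of some $\Omega'\subset\Omega$, then they agree at all but $O(\epsilon N)$ points of $\Omega'$. Indeed, for a uniformly random $G\subset\Omega'$, each $\omega\in\Omega'$ with $\sigma\omega\ne\sigma'\omega$ has $\sigma\omega\in\sigma G\setminus\sigma'G$ with probability at least $1/4$.

\emph{The relations.} Consider the link of a relation $(f,g,h)$. For each $G$, property 4) and (\ref{eq:perm}) give a set $B$ with $|B|\ge|G|-\epsilon N$ and
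\[
\alpha_{\sigma_fB}\cup\beta_B\preceq\alpha_{\sigma_hG}\cup\beta_{\tau_gG}.
\]
By (\ref{eq:free}) and a comparison of sizes, $B\approx\tau_gG$ and $\sigma_fB\approx\sigma_hG$. So $\sigma_f\tau_g$ and $\sigma_h$ agree at all but $O(\epsilon N)$ points. The relation $(e,g,g)$ shows that the same is true of $\tau_g$ and $\sigma_g$. Hence $\sigma_f\sigma_g\omega=\sigma_h\omega$ at all but $O(\epsilon N)$ points.

\emph{The formula.} For $f,g\in\mathcal G$, let $\Omega'=\{\omega:\alpha^f_\omega=\alpha^g_\omega\}$. For $G\subset\Omega'$, property 3) and (\ref{eq:perm}) give $\alpha_{\sigma_fG}\equiv\alpha_{\sigma_gG}$, so $\sigma_fG\approx\sigma_gG$. Thus, outside a set of $O(\epsilon N)$ points, $\alpha^f_\omega=\alpha^g_\omega$ implies $\sigma_f\omega=\sigma_g\omega$. The formula $\varphi$ is monotone, and by (\ref{eq:label}) it holds for the identifiers. So it holds for the permutations at all but $O(\epsilon N)$ points.

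All but a fraction $O(\epsilon)$ of the points of the model are therefore good. Since $\epsilon$ was arbitrary, the machine halts by Lemma \ref{lem:model}.
\end{IEEEproof}

The alphabets in this construction grow with the machine. Theorem \ref{thm:main} therefore leaves room for exact solutions for particular sources, including Gaussian ones. We also do not know whether some computable bound can improve the worst-case factor of Theorem \ref{thm:approx}.

\end{document}
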